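\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Bc}{\mathcal B}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Lc}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\dd}{\mathrm d}
\newcommand{\ad}{\mathrm{ad}}

\title[Exact normal forms for NLS without cubic term]{Exact normal forms and stability of small solutions to nonlinear Schr\"odinger equations without cubic term}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
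We study nonlinear Schr\"odinger equations on the circle with no external parameter and with an arbitrary analytic nonlinearity. The cubic term may vanish, as it does for the quintic equation. For Gaussian data with Fourier coefficients of size $\eps(1+|a|)^{-s}$, with $s$ large and $\eps$ small, we prove that on a set of probability at least $1-2^{-cs}$ the flow is conjugate to an integrable flow, with no remainder. These solutions are global and almost periodic, and their actions and Sobolev norms are almost preserved for all times. This removes both the hypothesis on the cubic term and the restriction on time from the stability theorem of Bernier, Faou and Gr\'ebert. The probability has the optimal form: without cubic term, Sobolev stability fails with probability at least $2^{-6s}$, however small $\eps$ is.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic question about a Hamiltonian PDE on a compact domain is how long its small solutions satisfy
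\begin{equation}\label{star}
\|u(t)\|_{H^{s'}}\le 2\|u(0)\|_{H^{s'}}
\end{equation}
in a Sobolev norm that no conservation law controls. If the linear frequencies are non-resonant, Birkhoff normal forms give \eqref{star} for data of size $\eps$ and $|t|\le\eps^{-M}$, where $M$ is arbitrary and $s'$ is large \cite{BG06}. Non-resonance is usually obtained from external parameters. With a random convolution potential, the Schr\"odinger equation even has full dimensional invariant tori \cite{Bou05}, and these carry most small Gevrey data \cite{BCGP24}. Tori with polynomially decaying actions, asked for in \cite[Problem 7.1]{Kuk04}, are studied for this model in \cite{TL26}.

This paper concerns the equation without parameters,
\begin{equation}\tag{NLS}\label{nls}
iu_t=-u_{xx}+\varphi(|u|^2)u,\qquad x\in\T=\R/2\pi\Z,
\end{equation}
where $\varphi$ is real analytic near $0$ and not constant. After a change of gauge $\varphi(0)=0$, and we write
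$$
\int_0^y\varphi=\sum_{n\ge p}g_ny^n,\qquad g_p\ne0,\quad p\ge2 .
$$
Thus $p=2$ means $\varphi'(0)\neq0$, and the quintic equation has $p=3$.

All the linear frequencies are integers. When $p=2$, however, the resonant quartic part of the Hamiltonian depends only on the actions $|u_a|^2$, and it can be used to move the frequencies \cite{KP96}. In this way Bourgain \cite{Bou00} proved stability of typical small data for times $\eps^{-M}$. Bernier, Faou and Gr\'ebert \cite{BFG20} built a rational normal form, integrable up to a remainder of any prescribed order. They deduced stability for times $\eps^{-M}$ with probability $1-\eps^{1/3}$, the required regularity growing with $M$. Later works reach sub-exponential times for Gevrey data \cite{LX23} and treat non-rectangular tori \cite{BC24}. For infinite times, Bernier, Gr\'ebert and Robert \cite{BGR24} and Bernier and Procesi \cite{BP26} constructed infinite dimensional and then full dimensional tori. Their actions decay super-exponentially, so they do not describe typical data.

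All these results need a cubic term, and the introduction of \cite{BFG20} singles this out as a limitation of the method. For $p\ge3$ the leading resonant terms exchange energy between modes \cite{GT12}. Quasi-periodic solutions are known \cite{PP15,HP17}, but to our knowledge there was no stability theorem for typical data over arbitrary polynomial times.

We take the initial datum
\begin{equation}\label{data}
u(0,x)=\eps\sum_{a\in\Z}X_a\jp a^{-s}e^{iax},\qquad \jp a:=1+|a|,
\end{equation}
where the $X_a$ are independent standard complex Gaussian variables. There are two results.

$\bullet$ {\bf Exact normal form and stability for all times} (Theorems \ref{main} and \ref{stab}). For every $\varphi$, every large $s$ and every small $\eps$, the datum \eqref{data} lies on a full dimensional invariant torus with probability at least $1-2^{-cs}$. Then \eqref{star} holds with $s'=s-1$ for all $t\in\R$.

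$\bullet$ {\bf Optimality of the probability} (Theorem \ref{instab}). For $p\ge3$, the same inequality fails with probability at least $2^{-6s}$. So the literal extension of \cite{BFG20}, with a probability tending to one as $\eps\to0$, is false.

\medskip
Several tools come from earlier work. We iterate on shrinking sets of actions, as in \cite{Arn63}, and divide by functions of the actions, as in \cite{BFG20}. The first change of variables is Treschev's continuous averaging \cite{Tre97}. Expanding around a dominant plane wave is an idea of \cite{FGL13}. The need for an operator bound on the derivative of the frequency map, and the role of a kernel of Hilbert type in it, appear in \cite{BGR24,BP26}. Fractional moments of small denominators go back to \cite{AM93}, and they are used for a normal form step in \cite{TL26}. Gaussian measures are transported by Liouville's theorem and an energy estimate, as in \cite{Tzv15}. No theorem from these papers is needed below.

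We do not treat higher dimensions or the Schr\"odinger--Poisson equation. Unlike the sets of \cite{BFG20}, our stable set is not open, and we draw the phases at random as well as the actions. For $p=2$ we make no attempt to recover a probability tending to one with $\eps$. The constants are far from optimal.

\section{Statement of the results and sketch of the proof}

\subsection{Main results}
We identify a function with its Fourier coefficients and set $\|u\|_{H^{s'}}^2=\sum\jp a^{2s'}|u_a|^2$. Let $\Pb$ be the law of $(X_a\jp a^{-s})_{a\in\Z}$, and let
$$
\sigma_a=(1+\log\jp a)\jp a^{-s},\qquad \|z\|_s=\sup_a\frac{|z_a|}{\sigma_a},\qquad \Bc(R)=\{\|z\|_s\le R\}.
$$
The norm $\|z\|_s$ is finite almost surely. The ball $\Bc(R)$ is compact for coordinatewise convergence. On it this topology coincides with those of $\ell^1$ and of $H^{s'}$, $s'<s-\frac12$. The actions of $z$ are $I(z)=(|z_a|^2)_{a\in\Z}$.

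\begin{theorem}\label{main}
For every $p\ge2$ there are $c>0$ and $s_0$ with the following property. Let $s\ge s_0$ and $0<\eps<\eps_0(s,\varphi)$. There exist a compact set $\Cc\subset\Bc(s)$, invariant under all rotations $z_a\mapsto e^{i\theta_a}z_a$, a continuous injective map $\tau:\Cc\to\Bc(2s)$, and real frequencies $\omega_a$ depending only on $I(z)$, such that
\begin{itemize}
\item[(i)] $\|\tau(z)-z\|_s\le2^{-cs}\min(1,|z_0|)$ for all $z\in\Cc$;
\item[(ii)] for all $z\in\Cc$, the function $t\mapsto\eps\,\tau\big((e^{-it\omega_a}z_a)_{a\in\Z}\big)$ solves \eqref{nls} on $\R$;
\item[(iii)] $\Pb(\Cc)\ge1-2^{-cs}$ and $\Pb(\tau(\Cc))\ge1-2^{-cs}$.
\end{itemize}
\end{theorem}

This is proved in Section \ref{secNF}. The next two theorems are proved in Section \ref{secdyn}.

\begin{theorem}\label{stab}
Under the same assumptions, the following holds with probability at least $1-2^{-cs}$. The solution of \eqref{nls} with datum \eqref{data} is global, it is almost periodic in $H^{s'}$ for every $s'<s-\frac12$, and for all $t\in\R$ and $a\in\Z$
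$$
\big||u_a(t)|-|u_a(0)|\big|\le2^{1-cs}\eps\sigma_a,\qquad \|u(t)\|_{H^{s-1}}\le2\|u(0)\|_{H^{s-1}}.
$$
\end{theorem}

\begin{theorem}\label{instab}
Let $p\ge3$, $s\ge s_0(p)$ and $0<\eps<\eps_0(s,\varphi)$. With probability at least $2^{-6s}$, the solution with datum \eqref{data} satisfies
$$
\|u(t)\|_{H^{s-1}}\ge(5/4)^s\|u(0)\|_{H^{s-1}}
$$
at some time $0<t\le C(s,\varphi)\eps^{2-2p}$.
\end{theorem}

Hence, for $p\ge3$ and all small $\eps$, the probability that \eqref{star} ever fails in $H^{s-1}$ lies between $2^{-6s}$ and $2^{-cs}$.

\subsection{Sketch of proof}
For $p\ge3$ the integrable and non-integrable resonant terms have the same size in $\eps$. The small parameter is instead $2^{-s}$, the size of the non-zero modes compared with the zero mode. The integrable part has a Hessian of order one, while every non-integrable resonant monomial contains at least four non-zero modes. Since $2^{-s}$ does not tend to zero with $\eps$, a fixed number of steps cannot give a small remainder, and we build a convergent scheme.

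\medskip
{\em (i)} We write Hamiltonians as $\sum f_\ell(I)z^\ell$, where $z^\ell$ contains no action, and measure the coefficients in a weighted $\ell^{1/3}$ norm. At each step the actions lie in a box of side $r$. We cut it into boxes of side $r_+\ll r$, and on each of them we remove the terms whose denominator exceeds $r_+$.

\medskip
{\em (ii)} We impose no Diophantine condition. A given term survives with small probability, so by Markov's inequality the $\ell^{1/3}$ norm of all surviving terms is small on most boxes.

\medskip
{\em (iii)} A term that involves only high modes may survive with large probability, because the actions of these modes have a tiny range. The weights of such modes shrink from one step to the next. Proposition \ref{key} shows that the two gains complement each other.

\medskip
{\em (iv)} Monomials of all lengths occur, so the Hessian of the integrable part must be controlled as an operator. This bound comes from a tree expansion (Appendix \ref{app}) and is carried along in the norm.

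\section{General setting}

\subsection{Hamiltonian formalism}
With $u=\eps z$, equation \eqref{nls} becomes $i\dot z_a=\partial_{\bar z_a}H$, where
\begin{equation}\label{ham}
\begin{gathered}
H=H_2+\kappa K,\qquad H_2=\sum_aa^2|z_a|^2,\qquad \kappa=g_p\eps^{2p-2},\\
K=\sum_{n\ge p}\frac{g_n}{g_p}\eps^{2n-2p}\int_\T|z|^{2n}\frac{\dd x}{2\pi}.
\end{gathered}
\end{equation}
The derivative of $F$ along the flow of $G$ is
$$
\ad_GF=\{F,G\}=-i\sum_a(\partial_{z_a}F\,\partial_{\bar z_a}G-\partial_{\bar z_a}F\,\partial_{z_a}G).
$$
The phase space $\Ec$ is the Banach space with norm $\sup\jp a^4|z_a|$. The function $H_2$ is smooth on $\Ec$, and $\Ec$ induces on $\Bc(R)$ the topology described above. Complex actions lie in the space $E$ with norm $\sup\jp a^8|I_a|$. We write $\partial_a=\partial/\partial I_a$, and $e_a$ for the coordinate vectors.

Under $\Pb$ the actions are independent exponential variables with means
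$$
\lambda_a=\jp a^{-2s}.
$$
If $A\subset\ell^1$ is compact and continuous maps $\phi_k:A\to\ell^1$ converge uniformly to $\phi$, then
\begin{equation}\label{usc}
\Pb(\phi(A))\ge\limsup_k\Pb(\phi_k(A)),
\end{equation}
because every neighborhood of the compact set $\phi(A)$ contains $\phi_k(A)$ for large $k$.

\subsection{Irreducible monomials}
For a finitely supported $\ell\in\Z^\Z$ with positive and negative parts $\ell^\pm$, set
$$
z^\ell=\prod_az_a^{\ell_a^+}\bar z_a^{\ell_a^-},\quad |\ell|=\sum_a|\ell_a|,\quad \Delta_\ell=\sum_aa^2\ell_a,\quad [\ell]=|\ell|+s|\Delta_\ell| .
$$
Then $\{Z(I),z^\ell\}=i(\ell\cdot\nabla Z)z^\ell$. Let $\mu_1\ge\mu_2\ge\cdots$ be the absolute values of the indices of the $|\ell|$ factors of $z^\ell$, with $\mu_i=0$ for $i>|\ell|$. Let $\Lc$ be the set of $\ell\ne0$ such that $\sum\ell_a=\sum a\ell_a=0$.

\begin{lemma}\label{arith}
Let $\ell\in\Lc$.
\begin{itemize}
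\item[(i)] $|\ell|$ is even and at least $4$. If $|\ell|=4$ then $\Delta_\ell\ne0$.
\item[(ii)] $\mu_1\le3(|\ell|\mu_4)^2+|\Delta_\ell|$. In particular $\mu_4\ge1$ if $\Delta_\ell=0$.
\item[(iii)] $\jp{\mu_1}\le e^{|\Delta_\ell|}\jp{\mu_2}\prod_{i\ge3}\jp{\mu_i}^{1/4}$.
\end{itemize}
\end{lemma}
\begin{proof}
The monomial $z^\ell$ never contains both $z_a$ and $\bar z_a$. So (i) follows from
\begin{equation}\label{fact}
(a+b-c)^2-(a^2+b^2-c^2)=2(a-c)(b-c).
\end{equation}
For (ii), let $S=\sum_{i\ge4}\mu_i$. If the three highest factors are all conjugated or all unconjugated, then $\mu_1^2\le S^2+|\Delta_\ell|$. Otherwise they are $z_az_b\bar z_c$ up to conjugation, with $c\ne a,b$, $|a+b-c|\le S$ and $|a^2+b^2-c^2|\le S^2+|\Delta_\ell|$. By \eqref{fact}, $|a-c|$ and $|b-c|$ are at most $S^2+|\Delta_\ell|/2$. Hence $\mu_1\le S+2S^2+|\Delta_\ell|$.

For (iii) we may assume $\mu_1>\mu_2$. Then
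$$
(\mu_1-\mu_2)(2\mu_2+1)\le\mu_1^2-\mu_2^2\le|\Delta_\ell|+\sum_{i\ge3}\mu_i^2,
$$
and therefore
$$
\frac{\jp{\mu_1}}{\jp{\mu_2}}\le e^{|\Delta_\ell|}\prod_{i\ge3}\Big(1+\frac{\mu_i^2}{(2\mu_i+1)(\mu_i+1)}\Big).
$$
For $\mu_i=0,1,2,3,4$ the factor equals $1,\frac76,\frac{19}{15},\frac{37}{28},\frac{61}{45}$, and it is always less than $\frac32<6^{1/4}$. In every case it is at most $\jp{\mu_i}^{1/4}$.
\end{proof}

\subsection{Parameters, weights and boxes}
Let $\nu>0$ be a small absolute constant. Set $r_0=2^{-s/20}$, $h_0=2$, and for $j\ge0$
$$
r_{j+1}=r_j^{1.01},\quad \rho_j=r_j^{1.05},\quad N_j=r_j^{-\nu},\quad d_j=\rho_jN_j^{-41},\quad h_{j+1}=h_j-N_j^{-1/2}.
$$
At step $j$ we omit the index $j$ and write $+$ for $j+1$. We put $q=r_+/r=r^{0.01}$.

\emph{The notation $A\lesssim B$ means $A\le N^CB$ with an absolute constant $C$, independent of $\nu,p,s,j$.} The parameters are chosen in the following order.
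\begin{enumerate}
\item $\nu$ is so small that $N^C\le r^{-10^{-6}}$ for the finitely many $C$ that occur.
\item $s$ is large, depending on $\nu$ and $p$. In particular $h_j\ge1$ for all $j$, and the quantities of the form $C_ps^{Cp}$ that occur are at most $N_0$.
\item $\eps$ is small, depending on $s$ and $\varphi$.
\end{enumerate}

A mode $a$ is \emph{active} if $\jp a\le N^5$. An index $\ell\in\Lc$ is \emph{short} if $[\ell]\le N$ and $\mu_4\le N$. By Lemma \ref{arith}(ii), a short index involves only active modes.

The weights at step $j$ are the positive numbers given by $w_0=2s$ and
$$
w_a^2=\max\big(\lambda_a^{0.04}\max(\lambda_a,r)^{0.7},\ \rho\jp a^{-8}\big),\qquad a\ne0 .
$$
Thus $w^\ell=\prod w_a^{|\ell_a|}$. The weights are non-increasing in $j$. For $s$ large,
\begin{gather}
w_a^2=\rho\jp a^{-8}\ \text{ and }\ w_{+,a}^2=\rho_+\jp a^{-8}\qquad\text{if }|a|>N,\label{W1}\\
2s\sigma_a\le\jp a^{-s/4}w_a\ \text{ for all }a,\qquad w_a^2\ge Nd\ \text{ for active }a.\label{W2}
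\end{gather}
Indeed $\lambda_a^{0.04}\le\rho_+\jp a^{-8}$ for $|a|>N$, and $w_a\ge\jp a^{-0.74s}$ for $a\ne0$. At step $0$ we have $w_a^2=\rho_0\jp a^{-8}$ for all $a\ne0$, since $\rho_0=2^{-0.0525s}$.

Let $J=\prod_a J_a$, where $J_0=[N_0^{-1/p},s^2]$ and $J_a=[0,s^2\sigma_a^2]$ for $a\neq0$. Then
\begin{equation}\label{PJ}
\Pb(I\notin J)\le N_0^{-1/p}+\sum_ae^{-s^2(1+\log\jp a)^2}\le2N_0^{-1/p}.
\end{equation}
Cut each $J_a$ into $2^k$ equal closed intervals, with the least $k\ge0$ for which their length is at most $r_j$. A \emph{box of generation $j$} is a product of such intervals. By \eqref{W1} and \eqref{W2}, $|J_a|\le r_+\jp a^{-8}$ for $|a|>N$. So only coordinates $|a|\le N$ are cut in generation $j+1$, and the boxes of that generation have $\ell^1$ diameter $\lesssim r_+$.

For a box $B$ and $0<t\le1$ we define, at step $j$, the open sets
\begin{align*}
D(B,t)&=\Big\{I\in E:\ \sum_a|I_a-I'_a|^{1/2}<t\sqrt d\ \text{ for some }I'\in B\Big\},\\
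U(B,t)&=\Big\{z\in\Ec:\ I(z)\in D(B,t),\ \sup_a|z_a|/w_a<1\Big\}.
\end{align*}
On $D(B,1)$ we have $\sum|I_a|^{1/2}\le2s$. For every mode $a$,
\begin{equation}\label{cauchy}
D(B,t)+\{\zeta e_a:|\zeta|\le d/16\}\subset D(B,t+\tfrac14).
\end{equation}

\section{Non-resonance conditions}

For $v\in E$ let
$$
\|v\|_Y=\|v\|_{\ell^2}+\Big|\sum_av_a\Big|\le2\|v\|_{\ell^1}.
$$
If $f$ is a holomorphic function of $I$, then $\|Df(I)\|$ and $\|D^2f(I)\|$ denote the norms of these linear and bilinear forms with respect to $\|\cdot\|_Y$.

The part of $\int|z|^{2p}\frac{\dd x}{2\pi}$ that depends only on the actions is
$$
Z^*(I)=\sum_{|\gamma|=p}\Big(\frac{p!}{\gamma!}\Big)^2I^\gamma,
$$
where $\gamma$ runs over multi-indices. It is a polynomial in the sums $\sum_aI_a^k$, $1\le k\le p$. Hence on $\{\|I\|_{\ell^1}\le4s^2\}$ the maps $DZ^*$ and $D^2Z^*$ are bounded and $\ell^1$-Lipschitz in the above norms, with constants $C_ps^{2p}$.

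\begin{definition}
Let $B$ be a box of generation $j$. A holomorphic function $Z$ on $D(B,1)$, real at real points, is \emph{admissible} if
$$
\|D(Z-Z^*)\|+\|D^2(Z-Z^*)\|\le\sum_{i\le j}r_i^{0.01}\qquad\text{on }D(B,1).
$$
Its small denominators are $\Omega_\ell=\Delta_\ell/\kappa+\ell\cdot\nabla Z$.
\end{definition}

An admissible function satisfies, for $k=1,2$,
\begin{equation}\label{adm}
\|D^kZ\|\le N_0\ \text{ on }D(B,1),\qquad \|D^kZ(I)-D^kZ^*(I_0e_0)\|\le N_0^{-3}\ \text{ for }I\in B.
\end{equation}
The next lemma says that a denominator is either large or can be moved using only modes up to $\mu_6$.

\begin{lemma}\label{twist}
Let $Z$ be admissible on $B$, let $\ell\in\Lc$, and let $m=\mu_6$. Either $|\Omega_\ell|\ge N_0^{-2}$ on $B$, or $m\ge1$ and there is a real unit vector $v\in\ell^2$, supported in $[-m,m]$, such that $D\Omega_\ell(I)v\ge N_0^{-2}$ on $B$.
\end{lemma}
\begin{proof}
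With $S=\sum_{a\ne0}I_a$, and up to terms of degree at least three in $(I_a)_{a\ne0}$,
$$
Z^*=I_0^p+p^2I_0^{p-1}S+p^2(p-1)^2I_0^{p-2}\Big(\frac12S^2-\frac14\sum_{a\ne0}I_a^2\Big).
$$
Put $\alpha=p^2-3p+1$ and $\beta=p(p-1)/2$, which are non-zero integers. If $\sum v_a=0$, then
\begin{align}
DZ^*(I_0e_0)\ell&=-p(p-1)I_0^{p-1}\ell_0,\label{grad}\\
D^2Z^*(I_0e_0)(\ell,v)&=p(p-1)I_0^{p-2}\Big(\alpha\ell_0v_0-\beta\sum_{a\ne0}\ell_av_a\Big).\label{hess}
\end{align}
Both $I_0^{p-1}$ and $I_0^{p-2}$ are at least $1/N_0$ on $B$.

Call $\ell$ exceptional if $|\ell|\le C_p$ and $(\Delta_\ell,\ell_0)\ne(0,0)$, with a suitable constant $C_p$. The first alternative holds for such an $\ell$. If $\Delta_\ell\neq0$ this is because $\kappa$ is small. If $\Delta_\ell=0$ it follows from \eqref{adm} and \eqref{grad}.

Suppose $m=0$. At most five factors have a non-zero index, so $|\ell|\le10$. If moreover $\ell_0=0$, then $|\ell|=4$ and $\Delta_\ell\ne0$. So $\ell$ is exceptional.

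Suppose $m\ge1$. Define $y_0=\alpha\ell_0$ and $y_a=-\beta\ell_a$ for $0<|a|\le m$. Let $\bar y$ be the mean of these $2m+1$ integers. Let $v=y-\bar y$ on $[-m,m]$ and $v=0$ elsewhere. At most five factors have their index outside $[-m,m]$, so $|\sum_{|a|\le m}\ell_a|\le5$. In terms of $y$ this gives
$$
|\bar y|\,\Big|\frac1\alpha-\frac{2m}\beta\Big|\le5+2|v_0| .
$$
The ratio $\beta/\alpha$ equals $-1$ for $p=2$, equals $3$ for $p=3$, and lies in $(0,2)$ for $p\ge4$. It is never equal to $2m$. Therefore
\begin{equation}\label{ybar}
m|\bar y|\le C_p(1+\|v\|_{\ell^2}),\qquad \|\ell\|_{\ell^2}\le5+\|y\|_{\ell^2}\le C_p(1+\|v\|_{\ell^2}).
\end{equation}
If $v=0$, then $y$ is constant. This constant is not zero, because $\ell_m$ or $\ell_{-m}$ is not zero. Hence $\ell_0\ne0$ and $|\ell|\le5+(2m+1)|\bar y|\le C_p$, so $\ell$ is exceptional.

If $v\ne0$, then $\|v\|_{\ell^2}\ge\frac12$ since $y$ is an integer vector, and \eqref{ybar} gives $\|\ell\|_{\ell^2}\le C_p\|v\|_{\ell^2}$. Both $\ell$ and $v$ have zero sum, and the bracket in \eqref{hess} equals $\|v\|_{\ell^2}^2$. So
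$$
D\Omega_\ell\,v=D^2Z(\ell,v)\ge(2N_0^{-1}-C_pN_0^{-3})\|v\|_{\ell^2}^2 .
$$
It remains to normalize $v$.
\end{proof}

\section{Probability estimates}

Let $B$ be a box of generation $j$ and let $Z$ be admissible on $B$. Conditionally on $I\in B$ the actions are independent. The law of $I_a$ is an exponential law restricted to an interval of length at least $\min(r/2,\lambda_a)$. So its density $\pi_a$ is decreasing on that interval, and
\begin{equation}\label{dens}
\pi_a\le4/\min(r,\lambda_a).
\end{equation}
A short index $\ell$ is \emph{resonant} on a box $B'\subset B$ of generation $j+1$ if $\min_{B'}|\Omega_\ell|<r_+$. In this section $B'$ is the random box that contains $I$.

\begin{lemma}\label{anti}
If $\ell$ is short and $m=\mu_6$, then
$$
\Pb(\ell\text{ is resonant on }B'\mid I\in B)\lesssim\frac{r_+}{\min(r,\lambda_m)} .
$$
This probability is zero if $m=0$.
\end{lemma}
\begin{proof}
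By \eqref{adm}, $\|D\Omega_\ell\|\lesssim1$. So if $\ell$ is resonant, then $|\Omega_\ell|<\delta$ on all of $B'$, where $\delta=N^Cr_+<N_0^{-2}$. We may thus assume the second alternative of Lemma \ref{twist}.

Let $G=\max(-\delta,\min(\Omega_\ell,\delta))$. Since $\pi_a$ is monotone, an integration by parts in $I_a$ gives $|\Eb(\partial_aG\mid I\in B)|\le2\delta\sup\pi_a$. Therefore
$$
N_0^{-2}\,\Pb(|\Omega_\ell|<\delta\mid I\in B)\le\sum_{|a|\le m}v_a\Eb(\partial_aG\mid I\in B)\le\frac{8\delta\sqrt{2m+1}}{\min(r,\lambda_m)} .
$$
We conclude because $m\le N$.
\end{proof}

\begin{proposition}\label{key}
For all numbers $b_\ell\ge0$ that do not depend on $B'$,
$$
\Eb\Big(\sum_{\ell\text{ resonant on }B'}(b_\ell w_+^\ell)^{1/3}\ \Big|\ I\in B\Big)\lesssim q^{0.7}\sum_{\ell\text{ short}}(b_\ell w^\ell)^{1/3}.
$$
\end{proposition}
\begin{proof}
Fix a short $\ell$ with $m=\mu_6\ge1$, and let
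$$
y=\frac{\max(\lambda_m,r_+)}{\max(\lambda_m,r)}\in[q,1].
$$
By Lemma \ref{anti}, $\ell$ is resonant with probability $\lesssim\min(1,r_+/\min(r,\lambda_m))=q/y$. For $|a|\ge m$ the definition of the weights gives $w_{+,a}^2/w_a^2\le\max(y^{0.7},q^{1.05})=y^{0.7}$. At least six factors of $z^\ell$ have such an index, so $w_+^\ell\le y^{2.1}w^\ell$. The contribution of $\ell$ is thus $\lesssim qy^{-0.3}(b_\ell w^\ell)^{1/3}$, and $qy^{-0.3}\le q^{0.7}$.
\end{proof}

\section{A class of Hamiltonians}

\subsection{Construction of the class}
For $f$ holomorphic on an open set $D\subset D(B,1)$, set
$$
|f|_D=\sup_D\Big(|f|+d\|Df\|+\frac{d^2}2\|D^2f\|\Big).
$$
This norm is submultiplicative by Leibniz's rule. It obeys Cauchy's estimate: $|\partial_af|_{D'}\le|f|_D/\delta$ if $D'+\{\zeta e_a:|\zeta|\le\delta\}\subset D$. By \eqref{W2},
\begin{equation}\label{Ia}
|I_a|_D\le w_a^2/4+2d<w_a^2\qquad\text{for active }a.
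\end{equation}
For a series $F=\sum_\ell f_\ell(I)z^\ell$ over all finitely supported $\ell$, define
$$
\|F\|_{D,h}=\Big(\sum_\ell\big(|f_\ell|_D\,w^\ell e^{h[\ell]}\big)^{1/3}\Big)^3 .
$$
The cube root of this quantity is subadditive. If $\|F\|_{D(B,t),h}$ is finite, the series converges normally near $U(B,t)$ in the complex variables $(z,\bar z)$. Then $F$ is smooth on $U(B,t)$ and bounded there by its norm. We call $F$ \emph{real} if $f_{-\ell}=\overline{f_\ell}$ at real points.

The norm depends on the step through $w$ and $d$, and it does not increase when these are replaced by $w_+$ and $d_+$. Since $d_+\le d/64$, we also have $D_+(B',1)\subset D(B',\frac18)$ and $U_+(B',1)\subset U(B',\frac18)$.

\subsection{Structural lemmas}
In this subsection $B'$ is a box of generation $j+1$, and $\chi$ is a real series that contains only short indices and satisfies
$$
\|\chi\|:=\|\chi\|_{D(B',3/4),h}\le r^{1.075}.
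$$

\begin{lemma}\label{lie}
For every series $F$ and every $k\ge1$,
$$
\frac1{k!}\|\ad_\chi^kF\|_{D(B',1/4),h_+}\le\Big(\frac{N^C\|\chi\|}\rho\Big)^k\|F\|_{D(B',1/2),h}.
$$
\end{lemma}
\begin{proof}
Let $\gamma_a=\frac12(|\ell_a|+|\tilde\ell_a|-|\ell_a+\tilde\ell_a|)$. Then $z^\ell z^{\tilde\ell}=I^\gamma z^{\ell+\tilde\ell}$, and
\begin{multline}\label{bracket}
\{fz^\ell,\tilde fz^{\tilde\ell}\}=i\Big((\tilde f\,\tilde\ell\cdot\nabla f-f\,\ell\cdot\nabla\tilde f)I^\gamma\\
-f\tilde f\sum_a(\ell_a^+\tilde\ell_a^--\ell_a^-\tilde\ell_a^+)I^{\gamma-e_a}\Big)z^{\ell+\tilde\ell}.
\end{multline}
Let $\tilde fz^{\tilde\ell}$ be a term of $\chi$. Then $\gamma$ involves only active modes, so \eqref{Ia} and \eqref{W2} give
$$
|I^\gamma|_D\,w^{\ell+\tilde\ell}\le w^\ell w^{\tilde\ell},\qquad |I^{\gamma-e_a}|_D\,w^{\ell+\tilde\ell}\le w^\ell w^{\tilde\ell}/d\quad\text{if }\gamma_a\ge1.
$$
For $0\le\theta\le1$ let $h^\theta=h_++\theta(h-h_+)$. Let $D^\theta$ be the sum of $D(B',\frac14)$ and the closed polydisc of radius $\theta dN^{-11}$ in the active modes. There are at most $2N^5$ active modes, so $D^1\subset D(B',\frac12)$.

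When we pass from $\theta$ to $\theta-\delta$, Cauchy's estimate and \eqref{cauchy} give
$$
|\tilde\ell\cdot\nabla f|_{D^{\theta-\delta}}\le\frac{N^{12}}{\delta d}|f|_{D^\theta},\qquad
|\ell\cdot\nabla\tilde f|_{D^1}\le\frac{16|\ell|}d|\tilde f|_{D(B',3/4)} .
$$
The integer coefficients in the last sum of \eqref{bracket} have total size at most $N|\ell|$. The factors $|\ell|$ are absorbed by $|\ell|e^{-\delta(h-h_+)[\ell]}\le N^{1/2}/\delta$. Finally $[\ell+\tilde\ell]\le[\ell]+[\tilde\ell]$. Taking cube roots and summing over $\ell$ and $\tilde\ell$, we obtain
$$
\|\{F,\chi\}\|_{D^{\theta-\delta},h^{\theta-\delta}}\lesssim\frac{\|\chi\|}{\delta\rho}\|F\|_{D^\theta,h^\theta}.
$$
Apply this $k$ times with $\delta=1/k$, and use $k^k\le e^kk!$.
\end{proof}

\begin{lemma}\label{flow}
The time one flow $\Phi$ of $\chi$ is a smooth injective symplectic map from $U(B',\frac18)$ to $U(B',\frac14)$. It satisfies $F\circ\Phi=\sum_k\ad_\chi^kF/k!$ whenever $\|F\|_{D(B',1/2),h}<\infty$, and
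\begin{equation}\label{move}
\sum_a|I_a(\Phi(z))-I_a(z)|^{1/2}\le r^{0.01}\sqrt d .
\end{equation}
For points $z$ and compact subsets $A$ of $U(B',\frac18)\cap\Bc(s+1)$,
\begin{equation}\label{rel}
\|\Phi(z)-z\|_s\le r^{0.02},\qquad \Pb(\Phi(A))\ge e^{-r^{0.02}}\Pb(A).
\end{equation}
\end{lemma}
\begin{proof}
The sum $\chi=\sum\chi_\ell z^\ell$ is finite. Its equations
\begin{equation}\label{eqs}
i\dot z_a=\sum_\ell\big(z_az^\ell\partial_a\chi_\ell+\chi_\ell\,\partial_{\bar z_a}z^\ell\big),\qquad \dot I_a=i\sum_\ell\ell_a\chi_\ell z^\ell
\end{equation}
define a smooth vector field in $\Ec$, since $|\partial_a\chi_\ell|\le2\|D\chi_\ell\|$ for all $a$. The inactive actions are constant, and the active ones satisfy $|\dot I_a|\le\|\chi\|$. This gives \eqref{move} for times $|t|\le1$. By \eqref{Ia} the flow therefore stays in $U(B',\frac14)$. Taylor's formula and Lemma \ref{lie} give the expansion of $F\circ\Phi$.

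Let $\xi_a=2s\sigma_a$, and let $\ell$ be short. We use $w_a^2\ge d$ for the two highest factors, the first part of \eqref{W2} for the others, and then Lemma \ref{arith}(iii):
$$
\xi^\ell\lesssim\frac{w^\ell}\rho\jp{\mu_1}^{-s}\Big(\jp{\mu_2}\prod_{i\ge3}\jp{\mu_i}^{1/4}\Big)^{-s}\le\frac{w^\ell e^{[\ell]}}\rho\lambda_{\mu_1}.
$$
If $\ell_a\ne0$, then $\lambda_{\mu_1}\le\lambda_a\le\sigma_a^2$, and $|\partial_{\bar z_a}z^\ell|\le N\xi^\ell/\sigma_a$ on $\Bc(2s)$. So on this ball \eqref{eqs} yields
$$
\|\dot z\|_s+\sum_a|\dot I_a|/\lambda_a\lesssim\|\chi\|/\rho\le r^{0.025}.
$$
The first part of \eqref{rel} follows by continuity. Also, the sum of $I_a/\lambda_a$ over the active modes changes by at most $r^{0.02}$.

Now fix the inactive actions. The active modes follow a finite dimensional Hamiltonian flow, which preserves Lebesgue measure. The inactive modes are rotated by angles that do not depend on their own phases. Fubini's theorem gives the second part of \eqref{rel}.
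\end{proof}

\section{Exact normal form}\label{secNF}

\begin{definition}
A pair $(Z,P)$ is a \emph{normal form of order $j$} on a box $B$ of generation $j$ if $Z$ is admissible, $P$ is a real series over $\Lc$, and $\|P\|_{D(B,1),h}\le r^{2.09}$.
\end{definition}

\subsection{Resonant normal form}

\begin{proposition}\label{start}
There is a smooth injective symplectic map $\Psi$ on the ball of radius $3s$ of $\Ec$ such that $H\circ\Psi=H_2+\kappa\widetilde K$, where $\widetilde K$ has a smooth vector field in $\Ec$, and
\begin{itemize}
\item[(i)] $\widetilde K=Z+P$, where $(Z,P)$ is a normal form of order $0$ on every box of generation $0$;
\item[(ii)] $\|\Psi(z)-z\|_s\le r_0$ on $\Bc(2s)$;
\item[(iii)] $\Pb(\Psi(A))\ge e^{-r_0}\Pb(A)$ for every compact $A\subset\Bc(2s)$.
\end{itemize}
\end{proposition}

The proof uses an expansion in trees. A \emph{diagram} $\Gamma$ is a finite tree with $2n$ additional free edges, called leaves. Every half-edge at a vertex has a sign $\delta=\pm1$. Each vertex carries as many $+$ as $-$ signs, and the two halves of an inner edge have opposite signs.

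A \emph{labelling} gives each edge an integer $a$ so that $\sum\delta a=0$ at every vertex. It is determined by the labels $\mathbf a=(a_1,\dots,a_{2n})$ of the leaves, which are subject only to $\sum\delta_ia_i=0$. Let $z_{\mathbf a}$ be the product of the $z_{a_i}$ over the $+$ leaves and of the $\bar z_{a_i}$ over the $-$ leaves. At a vertex $v$ set $\Delta_v=\sum\delta a^2$, and let
$$
\Delta=\sum_v\Delta_v=\sum_i\delta_ia_i^2,\qquad M=\max_v|\Delta_v| .
$$
To a bounded function $\mathfrak m$ of the family $(\Delta_v)_v$ we attach the polynomial $F_{\Gamma,\mathfrak m}=\sum_{\mathbf a}\mathfrak m\,z_{\mathbf a}$. Set $\mathfrak n_\ell=\frac{|\ell^+|!\,|\ell^-|!}{\ell^+!\,\ell^-!}$. The next lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{coef}
Suppose that $|\mathfrak m|\le e^{-5s|\Delta|}/(1+M)$, and write $F_{\Gamma,\mathfrak m}=\sum_{|\ell|\le2n}f_\ell(I)z^\ell$. If $\sum|I_a|^{1/2}\le2s$, then, with an absolute constant $C$,
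$$
|f_\ell(I)|+\|Df_\ell(I)\|+\|D^2f_\ell(I)\|\le(Cs)^{2n}\mathfrak n_\ell\,e^{-5s|\Delta_\ell|}.
$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{start}]
{\bf First step: Averaging.} A function of $\Delta$ acts on a series by multiplying each monomial. Let $T=10s$. For $0\le t\le T$ we solve
\begin{equation}\label{avg}
\partial_tK_t=-|\Delta|K_t+\{K_t,\chi_t\},\qquad \chi_t=i\kappa\,\mathrm{sgn}(\Delta)K_t,\qquad K_0=K,
\end{equation}
by iterating Duhamel's formula. The bracket of $F_{\Gamma',\mathfrak m'}$ and $F_{\Gamma'',\mathfrak m''}$ is a sum of at most $(2n')(2n'')$ polynomials $F_{\Gamma,\pm i\mathfrak m'\mathfrak m''}$, where $\Gamma$ joins two leaves of opposite signs. So $K_t=\sum_\Gamma F_{\Gamma,\mathfrak m_\Gamma(t)}$, each diagram being counted once for each way of building it. We claim that a diagram with $k$ vertices satisfies
\begin{equation}\label{mult}
|\mathfrak m_\Gamma(t)|\le b_\Gamma|\kappa t|^{k-1}\frac{e^{-t|\Delta|/2}}{1+tM},
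\end{equation}
where $b_\Gamma=2|g_n/g_p|\eps^{2n-2p}$ if $k=1$, and $b_\Gamma=\frac3{k-1}b_{\Gamma'}b_{\Gamma''}$ if $k\ge2$.

For $k=1$ the multiplier is a constant times $e^{-t|\Delta|}$, and the claim is clear. For $k\ge2$ we use $|\Delta|\le|\Delta'|+|\Delta''|$ to extract $e^{-t|\Delta|/2}$ from Duhamel's integral. For $k=2$, keeping the exact multipliers of the two vertices, what remains is at most
$$
\int_0^te^{-t'M/2}\dd t'\le\frac{3t}{1+tM}.
$$
For $k\ge3$ what remains is at most
$$
\int_0^t\frac{t'^{\,k-2}}{1+t'M}\dd t'\le\frac{t^{k-1}}{(k-2)(1+tM)} .
$$
This proves \eqref{mult}.

The series $\sum_\Gamma b_\Gamma\vartheta^{k-1}y^{2n}$ is majorized by the solution of
$$
\partial_\vartheta W=3(\partial_yW)^2,\qquad W(0,y)=2\sum_{n\ge p}|g_n/g_p|\eps^{2n-2p}y^{2n}.
$$
Fix $R>0$. For small $\eps$ this datum is majorized by a fixed function holomorphic in $|y|<2R$. By the Cauchy--Kovalevskaya theorem, the series is then bounded at $y=R$ and at some $\vartheta>0$ independent of $\eps$. Call \emph{principal} the diagram with $k=1$ and $n=p$. Since $\kappa T\to0$ as $\eps\to0$, we get for every fixed $R$
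\begin{equation}\label{small}
\sum_{\Gamma\text{ not principal}}b_\Gamma|\kappa T|^{k-1}R^{2n}\longrightarrow0\qquad(\eps\to0).
\end{equation}

The norms of $\ell^1$ and $\Ec$, and the norm $\|\cdot\|_s$, are algebra norms for convolution up to constants. So on any fixed ball of these spaces, for small $\eps$, the Hamiltonians $K_t$ and $\chi_t$ are real and have smooth vector fields. The vector field of $\chi_t$ is $O(\kappa)$ in $C^1$. Equation \eqref{avg} says that $H_t=H_2+\kappa K_t$ satisfies $\partial_tH_t=\{H_t,\chi_t\}$. Thus $H_t$ is constant along the trajectories of $-\chi_t$. Let $\Psi$ send the value of such a trajectory at time $T$ to its value at time $0$. Then $H\circ\Psi=H_2+\kappa K_T$, and (ii) holds.

\medskip
{\bf Second step: Proof of (i).} Let $Z$ be the term $\ell=0$ of $\widetilde K=K_T$, and let $P=\widetilde K-Z$. At step $0$, the multinomial formula gives
$$
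\sum_{|\ell^+|=|\ell^-|=k}(\mathfrak n_\ell w^\ell)^{1/3}\le\Big(\sum_aw_a^{1/3}\Big)^{2k}\le s^{2k}.
$$
We group the diagrams by degree and apply Lemma \ref{coef} and \eqref{small}. As $\eps\to0$, the non-principal diagrams contribute $o(1)$ to the norm of $P$ and to $\|DZ\|+\|D^2Z\|$. The principal diagram contributes exactly $Z^*$ to $Z$. So $Z$ is admissible.

The principal terms with $\Delta_\ell\ne0$ have norm $\lesssim e^{-3s}$. Those with $\Delta_\ell=0$ and $\ell\ne0$ contain four non-zero modes, by Lemma \ref{arith}(ii). Their norm is therefore
$$
\lesssim\Big(\sum_{a\ne0}w_a^{1/3}\Big)^{12}\lesssim\rho_0^2=r_0^{2.1}.
$$
This proves (i).

\medskip
{\bf Third step: Proof of (iii).} Consider a monomial $z_{\mathbf a}$ with $\Delta\neq0$. Order its indices so that $|a_1|\ge|a_2|\ge\cdots$, and let $S=\sum_{i\ge3}|a_i|$. We claim that
\begin{equation}\label{energy}
\Big|\sum_i\delta_i\jp{a_i}^{2s}\Big|\le C_s\,n|\Delta|\jp S^4\jp{a_1}^{2s-2}.
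\end{equation}
This is clear if $|a_1|\le4S^2$. Otherwise the terms $i\ge3$ contribute at most $C_sn\jp{a_1}^s$, and there are three cases.
\begin{itemize}
\item If $\delta_1=\delta_2$, then $|\Delta|\ge a_1^2/2$.
\item If $\delta_1\ne\delta_2$ and $a_1=a_2$, the first two terms cancel.
\item If $\delta_1\ne\delta_2$ and $0<|a_1-a_2|\le S$, then $|\Delta|\ge|a_1|/2$, and the first two terms add up to at most $2sS\jp{a_1}^{2s-1}$.
\end{itemize}
This proves \eqref{energy}.

Define $\Psi_L$ like $\Psi$, keeping only the monomials of $\chi_t$ whose indices lie in $[-L,L]$. It preserves Lebesgue measure in these modes and fixes the others. By Gronwall's lemma, $\Psi_L\to\Psi$ in $\ell^1$, uniformly on $\Bc(2s)$.

Let $Q_L=\sum_{|a|\le L}I_a/\lambda_a$. Its bracket with $z_{\mathbf a}$ is $iz_{\mathbf a}$ times the sum in \eqref{energy}. Trajectories from $\Bc(2s)$ stay in $\Bc(3s)$, and $\int_0^Te^{-t|\Delta|/2}\dd t\le2/|\Delta|$. So on $\Bc(2s)$
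$$
|Q_L\circ\Psi_L-Q_L|\le C_s|\kappa|\sum_\Gamma b_\Gamma|\kappa T|^{k-1}n\sum_{\mathbf a}\jp S^4\jp{a_1}^{2s-2}\prod_i(3s\sigma_{a_i}).
$$
By the momentum condition, $a_2$ is determined by the other indices and $\sigma_{a_2}\le(2n)^s\sigma_{a_1}$. Also $\jp S\le\prod_{i\ge3}\jp{a_i}$ and $\sum\jp a^{2s-2}\sigma_a^2<\infty$. So the inner sum is at most $C_s^n$. By \eqref{small} the right-hand side is at most $r_0$ for small $\eps$, uniformly in $L$. Hence $\Pb(\Psi_L(A))\ge e^{-r_0}\Pb(A)$, and \eqref{usc} gives (iii).
\end{proof}

\subsection{The iterative step}

\begin{proposition}\label{step}
Let $(Z,P)$ be a normal form of order $j$ on $B$. There is a family of boxes $B'\subset B$ of generation $j+1$, called \emph{good}, whose union has conditional probability at least $1-r^{10^{-5}}$ in $B$, with the following property. For each good $B'$ there are a flow $\Phi$ as in Lemma \ref{flow} and a normal form $(Z_+,P_+)$ of order $j+1$ on $B'$ such that
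$$
\big(H_2+\kappa(Z+P)\big)\circ\Phi=H_2+\kappa(Z_++P_+)\qquad\text{on }U_+(B',1).
$$
Moreover $\|D(Z_+-Z)\|\le r_+^{0.01}$.
\end{proposition}
\begin{proof}
For a given $B'$, split $P=\sum f_\ell z^\ell$ into four parts:
\begin{itemize}
\item $P^{\rm long}$ contains the terms with $[\ell]>N$;
\item $P^{\rm high}$ contains those with $[\ell]\le N$ and $\mu_4>N$;
\item $P^{\rm res}$ contains the short terms that are resonant on $B'$;
\item $P^{\rm nr}$ contains the remaining short terms.
\end{itemize}

{\bf First step: Homological equation.} Let $\ell$ occur in $P^{\rm nr}$. By \eqref{adm} and \eqref{cauchy}, $\|D\Omega_\ell\|\lesssim1$ and $\|D^2\Omega_\ell\|\lesssim1/d$ on $D(B',\frac34)$. Every point of this domain is joined to $B'$ by a segment that lies in the domain and has $\ell^1$ length less than $d\le r^{0.04}r_+$. So $|\Omega_\ell|\ge r_+/2$ there, and $|1/\Omega_\ell|_{D(B',3/4)}\lesssim1/r_+$. Set
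$$
\chi=\sum_{\ell\text{ in }P^{\rm nr}}\frac{if_\ell}{\Omega_\ell}z^\ell .
$$
Then $\chi$ is real, $\|\chi\|\lesssim r^{2.09-1.01}=r^{1.08}$, and $\{H_2+\kappa Z,\chi\}=-\kappa P^{\rm nr}$. By Lemmas \ref{lie} and \ref{flow}, the new Hamiltonian is $H_2+\kappa(Z+P-P^{\rm nr}+R)$, where
$$
R=\sum_{k\ge1}\frac1{k!}\ad_\chi^k\Big(P-\frac{P^{\rm nr}}{k+1}\Big),\qquad \|R\|_{D(B',1/4),h_+}\lesssim r^{2.09+1.08-1.05}=r^{2.12}.
$$
Let $R_0$ be the term $\ell=0$ of $R$, and set
$$
Z_+=Z+R_0,\qquad P_+=P^{\rm long}+P^{\rm high}+P^{\rm res}+(R-R_0).
$$
We have $\|DR_0\|+\|D^2R_0\|\lesssim r^{2.12}/d^2\lesssim r^{0.02}$. So this quantity is at most $r_+^{0.01}$, and $Z_+$ is admissible.

\medskip
{\bf Second step: The new perturbation.} Let $\|\cdot\|_+$ be the norm of step $j+1$ on $D_+(B',1)$, with exponent $h_+$. It suffices to bound each of the four parts of $P_+$ by $r_+^{2.09}/64=r^{2.1109}/64$. This is already done for $R-R_0$. Next, using \eqref{W1} for four factors in the second inequality,
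$$
\|P^{\rm long}\|_+\le e^{-\sqrt N}r^{2.09}\le r^3,\qquad \|P^{\rm high}\|_+\le(\rho_+/\rho)^2r^{2.09}=r^{2.111}.
$$
Finally we declare $B'$ good if $\|P^{\rm res}\|_+\le r^{2.1109}/64$. Proposition \ref{key}, with $b_\ell=|f_\ell|_{D(B,1)}e^{h[\ell]}$, gives
$$
\Eb\big(\|P^{\rm res}\|_+^{1/3}\mid I\in B\big)\lesssim(q^{2.1}r^{2.09})^{1/3}=r^{2.111/3}.
$$
By Markov's inequality, the other boxes have conditional probability $\lesssim r^{0.0001/3}$. This is at most $r^{10^{-5}}$.
\end{proof}

\subsection{Proof of the normal form theorem}

\begin{proof}[Proof of Theorem \ref{main}]
Start from Proposition \ref{start} on all boxes of generation $0$, and apply Proposition \ref{step} repeatedly on the good boxes.

\medskip
{\bf First step: The set $\Cc$.} Let $\Cc$ be the set of $z$ with $I(z)\in J$ such that, for every $j\ge0$,
\begin{itemize}
\item each $I_a(z)$ is at distance at least $\rho_j$ from the points at which $J_a$ is cut in generation $j+1$;
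\item the box $B_{j+1}$ of generation $j+1$ that contains $I(z)$ is good.
\end{itemize}
This set is compact, invariant under rotations, and contained in $\Bc(s)$. Each $B_j$ is locally constant on it.

If $J_a$ is cut in generation $j+1$, then $|a|\le N$ and $r_+\lesssim\lambda_a$. By \eqref{dens} in that generation, the first condition fails with probability $\lesssim\rho/r_+=r^{0.04}$. Together with \eqref{PJ} this gives
\begin{equation}\label{PC}
1-\Pb(\Cc)\le2N_0^{-1/p}+2\sum_jr_j^{10^{-5}}\le2^{-c_1s},\qquad c_1=c_1(p)>0 .
\end{equation}

{\bf Second step: Convergence.} A point $z\in\Cc$ determines normal forms $(Z^{(j)},P^{(j)})$ and maps $\Phi_j:U_{j+1}(B_{j+1},1)\to U_j(B_j,1)$. It belongs to all these open sets. Let $\tau_{j,k}=\Phi_j\circ\cdots\circ\Phi_{k-1}$. Summing \eqref{move} and \eqref{rel}, we get
\begin{equation}\label{tot}
\|\tau_{j,k}(z)-z\|_s\le2r_j^{0.02},\qquad \sum_a|I_a(\tau_{j,k}(z))-I_a(z)|^{1/2}\le\tfrac12\sqrt{d_j}.
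\end{equation}
Fix $j$ and $a$. Let $F_k$ be the coordinate of index $a$ of $\tau_{j,k}$, and let $\|\cdot\|_{(k)}$ be the norm of step $k$ on $D_k(B_k,1)$. By Lemmas \ref{lie} and \ref{flow}, $F_k$ is a series of our class and
$$
\|F_{k+1}-F_k\|_{(k+1)}\le r_k^{0.02}\|F_k\|_{(k)} .
$$
So $\|F_k\|_{(k)}$ is bounded, uniformly in $k$ and in the boxes, and $F_k$ converges uniformly on $\Cc$. With \eqref{tot}, this shows that $\tau_{j,k}$ converges in $\Ec$, uniformly on $\Cc$, to a continuous map $\tau_{j,\infty}$. The bounds \eqref{tot} hold for $k=\infty$. Hence $\tau_{j,\infty}(z)\in U_j(B_j,1)$ and $\tau_{j,\infty}=\Phi_j\circ\tau_{j+1,\infty}$.

The maps $\tau_{0,k}$, $k\le\infty$, are injective on $\Cc$. Indeed, suppose that $\tau_{j,k}(z)=\tau_{j,k}(z')$ with $j<k$. By \eqref{tot}, the actions of $z$ and $z'$ differ by less than $\rho_j$. So these points have the same box $B_{j+1}$ and the same map $\Phi_j$. Thus $\tau_{j+1,k}(z)=\tau_{j+1,k}(z')$. By induction $z=z'$; when $k=\infty$ we use \eqref{tot} and let $j\to\infty$.

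\medskip
{\bf Third step: Proof of (i) and (iii).} Set $\tau=\Psi\circ\tau_{0,\infty}$. Then $\|\tau(z)-z\|_s\le3r_0^{0.02}$, while $|z_0|\ge N_0^{-1/2}$ on $\Cc$. This gives (i).

Apply \eqref{rel} separately for each box of generation $k$. The images are disjoint by injectivity, so $\Pb(\tau_{0,k}(\Cc))\ge e^{-2r_0^{0.02}}\Pb(\Cc)$. Now \eqref{usc}, Proposition \ref{start}(iii) and \eqref{PC} give (iii).

\medskip
{\bf Fourth step: Proof of (ii).} Let $z\in\Cc$. By Proposition \ref{step}, the numbers $\omega_a^k=a^2+\kappa\partial_aZ^{(k)}(I(z))$ have limits $\omega_a$. Let $z^k(t)=(e^{-it\omega_a^k}z_a)_a$, which lies in $\Cc$, and take $j=0$ in the definition of $F_k$. Since $\tau_{0,k}$ is symplectic,
$$
\frac{\dd}{\dd t}F_k(z^k(t))=\{F_k,H_2+\kappa Z^{(k)}\}=\{z_a,H\circ\Psi\}\circ\tau_{0,k}-\kappa\{F_k,P^{(k)}\},
$$
the brackets being evaluated at $z^k(t)$. For large $k$, the monomials of $F_k$ involve only modes that are active at step $k$. So \eqref{bracket} bounds the last bracket by $C\|F_k\|_{(k)}r_k^{2.09}/d_k$, which tends to zero.

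Integrate in time and let $k\to\infty$. The curve $\tau_{0,\infty}((e^{-it\omega_a}z_a)_a)$ satisfies, coordinate by coordinate, the integral form of the equations of $H\circ\Psi$. It is continuous with values in $\Bc(2s)$, so it is a $C^1$ solution in $\Ec$. Its image under $\eps\Psi$ solves \eqref{nls}.
\end{proof}

\section{Dynamical consequences and optimality}\label{secdyn}

\begin{proof}[Proof of Theorem \ref{stab}]
With probability at least $1-2^{-cs}$ we have $u(0)=\eps\tau(z)$ for some $z\in\Cc$. By uniqueness, $u$ is the solution of Theorem \ref{main}(ii). The linear motion is almost periodic in $\ell^1$, and $\tau$ is uniformly continuous from $\Cc$ to $H^{s'}$. So $u$ is almost periodic.

By Theorem \ref{main}(i), applied at times $0$ and $t$,
$$
\big||u_a(t)|-|u_a(0)|\big|\le2^{1-cs}\eps\min(1,|z_0|)\sigma_a .
$$
The sum $\sum\jp a^{2s-2}\sigma_a^2$ is an absolute constant, and $\|u(0)\|_{H^{s-1}}\ge\eps|z_0|/2$. The Sobolev bound follows for $s$ large.
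\end{proof}

\begin{proof}[Proof of Theorem \ref{instab}]
We use the resonant set $\{-1,0,2,3\}$, which is of the type studied in \cite{GT12}. Let $\psi=e^{-ix}+1+e^{2ix}$ and $\eta=3^{-s}\eps$. In this proof $\kappa=g_p\eta^{2p-2}$. The variables $v_a=e^{ia^2t}u_a/\eta$ satisfy
$$
i\dot v=\kappa\big(\mathcal N(t,v)+O(\eta^2)\big)\quad\text{in }\ell^1,\qquad\text{as long as }\|v\|_{\ell^1}\le5 .
$$
Here $\mathcal N$ is $p|v|^{2p-2}v$ conjugated by the linear flow. It is $2\pi$-periodic in $t$, and it is bounded and Lipschitz in $v$ with constants depending only on $p$.

The time average of the component $\mathcal N_3(t,\psi)$ is a sum of non-negative integers. It is at least $1$, because $z_2^2z_{-1}z_0^{p-3}\bar z_0^{p-1}\bar z_3$ has zero momentum and $\Delta=0$. Suppose that $\|v(0)-\psi\|_{\ell^1}\le\delta^2$, and let $t_*=\delta/|\kappa|$. Then $\|v(t)-\psi\|_{\ell^1}\le C_p\delta$ on $[0,t_*]$, and
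$$
|v_3(t_*)|\ge\delta-C_p\delta^2-O(|\kappa|+\eta^2)\ge\delta/2
$$
if $\delta=\delta(p)$ and then $\eps$ are small. Hence $\|u(t_*)\|_{H^{s-1}}\ge(4/3)^s\delta\eps/8$.

Now consider the event
$$
|3^s\jp a^{-s}X_a-\psi_a|\le\delta^2/6\ \text{ for }|a|\le2,\qquad \sum_{|a|\ge3}\jp a^{-2}|X_a|^2\le2 .
$$
On this event $\|u(0)\|_{H^{s-1}}\le5\eps$, and $\sum_{|a|\ge3}|v_a(0)|\le C(3/4)^s$ by the Cauchy--Schwarz inequality. So for large $s$ we have $\|v(0)-\psi\|_{\ell^1}\le\delta^2$, and the claimed growth occurs.

The last condition has probability at least $\frac12$, by Markov's inequality. Each of the other five puts $X_a$ in a disc of radius $\delta^2(\jp a/3)^s/6$ inside $\{|X|\le2\}$. By independence the event has probability at least $c_p(16/729)^s$, which exceeds $2^{-6s}$ for large $s$.
\end{proof}

\appendix
\section{Proof of Lemma \ref{coef}}\label{app}

In this appendix $C$ denotes absolute constants. A \emph{pair} consists of a $+$ leaf and a $-$ leaf with the same label.

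\begin{lemma}\label{kernel}
Let $\Gamma$ be a diagram and let $|\mathfrak m|\le1/(1+M)$. Choose one pair with a variable label $a$, or two disjoint pairs with variable labels $a$ and $b$. Fix the labels of the other leaves, with zero total momentum. Then $\mathfrak m$ becomes a function $\mathfrak m(a)$ or $\mathfrak m(a,b)$, and for all $\zeta,\zeta'\in\ell^1$
$$
\Big|\sum_a\mathfrak m(a)\zeta_a\Big|\le C\|\zeta\|_Y,\qquad \Big|\sum_{a,b}\mathfrak m(a,b)\zeta_a\zeta'_b\Big|\le C\|\zeta\|_Y\|\zeta'\|_Y .
$$
\end{lemma}
\begin{proof}
The label of an edge depends on $a$ exactly when the edge lies on the path $\Pi_a$ that joins the two leaves of the first pair. In that case $a$ enters with coefficient $\pm1$. The same holds for $b$ and the path $\Pi_b$. Each $\Delta_v$ is an integer polynomial of degree at most two in the variable labels, and $\sum_v\Delta_v$ is constant.

Consider one pair. If all the $\Delta_v$ are constant, so is $\mathfrak m$. Otherwise some $\Delta_v$ takes each integer value at most twice, and $\|\mathfrak m\|_{\ell^2}\le C$. This proves the first bound. For two pairs there are two cases.

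\medskip
\noindent\emph{Case 1: $\Pi_a$ and $\Pi_b$ have no common edge.} They then have at most one common vertex. If no $\Delta_v$ depends on $a$, the form equals $(\sum\zeta_a)(\sum\mathfrak m(b)\zeta'_b)$, and the first bound applies. The same holds with $a$ and $b$ exchanged.

Otherwise, since $\sum\Delta_v$ is constant, at least two of the $\Delta_v$ depend on $a$ and at least two depend on $b$. So there are vertices $v,v'$ such that $\Delta_v$ is a non-constant function of $a$ alone and $\Delta_{v'}$ is a non-constant function of $b$ alone. Then
$$
|\mathfrak m(a,b)|\le\frac2{2+|\Delta_v(a)|+|\Delta_{v'}(b)|}.
$$
Each of $|\Delta_v|$ and $|\Delta_{v'}|$ takes any value at most four times. By Hilbert's inequality this kernel is bounded on $\ell^2$.

\medskip
\noindent\emph{Case 2: $\Pi_a$ and $\Pi_b$ have a common edge.} Let $v$ be an end of their common part. Exactly three edges at $v$ have variable labels. By the momentum condition at $v$,
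$$
\Delta_v=\pm x^2\pm y^2\pm(k-x-y)^2+k',
$$
where $x=\pm a+\text{const}$, $y=\pm b+\text{const}$, and $k,k'$ are fixed integers. The row $x=k$ and the column $y=k$ give bounded forms, by the first bound. We remove them.

For fixed $x\ne k$, the function $y\mapsto\Delta_v$ is either quadratic with leading coefficient $\pm2$, or affine with slope $\pm2(x-k)$. In the first situation $\sum_y(1+|\Delta_v|)^{-1}\le C$. In the second, after omitting at most two values of $y$, we have $\sum_y|\Delta_v|^{-2}\le C(x-k)^{-2}$. So $|\mathfrak m|\le A_1+A_2$ with non-negative kernels, where $A_1$ has bounded row sums and $A_2$ has bounded Hilbert--Schmidt norm.

In the same way $|\mathfrak m|\le A_1'+A_2'$, where $A_1'$ has bounded column sums and $A_2'$ has bounded Hilbert--Schmidt norm. Hence
$$
|\mathfrak m|\le\min(A_1,A_1')+A_2+A_2' .
$$
The first kernel is bounded on $\ell^2$ by Schur's test, which ends the proof.
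\end{proof}

\begin{proof}[Proof of Lemma \ref{coef}]
All monomials that contribute to $f_\ell$ have $\Delta=\Delta_\ell$. We factor out $e^{-5s|\Delta_\ell|}$ and assume $|\mathfrak m|\le1/(1+M)$. Let $\overline{\mathfrak m}(\gamma)$ be the average of $\mathfrak m$ over the $n!^2$ ways of placing the factors of $I^\gamma z^\ell$ on leaves of the right sign. Then
$$
f_\ell(I)=\sum_{|\gamma|=n-|\ell|/2}c_\gamma\,\overline{\mathfrak m}(\gamma)I^\gamma,\qquad c_\gamma=\frac{n!^2}{(\gamma+\ell^+)!\,(\gamma+\ell^-)!}.
$$
Put $o_a=\gamma_a+|\ell_a|$, so that the denominator of $c_\gamma$ is $\prod_a\gamma_a!\,o_a!$. Differentiating,
\begin{align*}
\partial_af_\ell&=\sum_{|\gamma|=n-1-|\ell|/2}c_\gamma I^\gamma\,\frac{\overline{\mathfrak m}(\gamma+e_a)}{1+o_a},\\
\partial_a\partial_bf_\ell&=\sum_{|\gamma|=n-2-|\ell|/2}c_\gamma I^\gamma\,\frac{\overline{\mathfrak m}(\gamma+e_a+e_b)}{(1+o_a)(1+o_b+\mathbf 1_{a=b})}.
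\end{align*}
For fixed $\gamma$, the numerators are averages of kernels covered by Lemma \ref{kernel}. At most $2n$ of the $o_a$ are non-zero, so multiplication by $(1+o_a)^{-1}$ has norm at most $1+\sqrt{2n}$ for $\|\cdot\|_Y$. The term $\mathbf 1_{a=b}$ changes the kernel by a bounded diagonal matrix. So the two fractions define forms of norm at most $Cn$.

In all three sums, the multinomial formula gives
$$
c_\gamma\le C^n\mathfrak n_\ell\Big(\frac{|\gamma|!}{\gamma!}\Big)^2,\qquad
\sum_{|\gamma|=k}\Big(\frac{k!}{\gamma!}\Big)^2|I^\gamma|\le\Big(\sum_a|I_a|^{1/2}\Big)^{2k}\le(2s)^{2k}.
$$
The lemma follows.
\end{proof}

\end{document}
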